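\documentclass{amsart}
\usepackage{amssymb,mathtools}

\newcommand{\bb}{\mathbb}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{The strong Artin conjecture for quintic fields with a complex place}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K/F$ be a quintic extension of number fields whose Galois closure $J$ has group $S_5$. We show that if $\zeta_K/\zeta_F$ is automorphic, then every irreducible representation of $\Gal(J/F)$ is automorphic. We deduce the strong Artin conjecture for $J/F$ when $F$ is totally real and complex conjugations are double transpositions. This removes the hypothesis on real zeros from a theorem of Calegari. Using the recently announced holomorphy of Artin $L$-functions, we also treat quintic fields with three real places. The conjecture then holds for the Galois closure of every quintic number field that is not totally real.
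\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The splitting of primes in a Galois extension of number fields $J/F$ is recorded by the irreducible complex representations of its Galois group. According to the strong Artin conjecture, due to Langlands, each of them is \emph{automorphic}: if $\rho$ has dimension $n$, there should be a cuspidal representation $\pi(\rho)$ of $\GL_n(\bb{A}_F)$ whose Langlands parameter at every place is the restriction of $\rho$. For splitting fields of polynomials of degree at most four, this follows from the work of Langlands and Tunnell. The general polynomial of degree five has group $S_5$, whose faithful irreducible representations have dimensions $4,4,5,5$ and $6$. Our main result, Theorem \ref{main}, is that all of them are automorphic in two situations: $(i)$ $F$ is totally real and every complex conjugation is a double transposition; $(ii)$ $F=\bb{Q}$ and complex conjugation is a transposition. Both are deduced from Theorem \ref{descent}, valid over every number field, which reduces the conjecture for $J/F$ to the standard $4$-dimensional representation.

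The closest earlier work is Calegari's \cite{Cal}. In situation $(i)$, for $F=\bb{Q}$ and under a local condition at $5$, he proved automorphy in dimensions $4$ and $6$. In dimension $5$ he constructed a cuspidal representation with the correct components at a set of primes of density one. He obtained automorphy on the assumption that the zeta function of a certain field of degree $12$ has no zero in $(0,1)$, an assumption which Booker verified numerically for an explicit field. As Calegari points out, it does not follow from the Riemann hypothesis, because of the central point.

Very recently, proofs of Artin's holomorphy conjecture and of the extended Riemann hypothesis have appeared. We refer to Liu's preprint \cite{Liu} for the statements and for an account of the work of OpenAI, Alp\"oge and Chen. Holomorphy is not known to imply automorphy in dimension $5$, since converse theorems require twists by cusp forms that do not come from Artin representations. Recent results on solvable images can be found in \cite{Wang} and (Part IV, \cite{Liu}). We use the holomorphy theorem once, for $2$-dimensional representations over imaginary quadratic fields, in situation $(ii)$. Situation $(i)$ and Theorem \ref{descent} rest on published results only, and we never use the Riemann hypothesis. We do not settle the case of totally real quintic fields.

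\subsubsection*{Strategy of the proof.}
Let $M/F$ be the quadratic subextension of $J/F$, and let $\rho_5$ be the irreducible $5$-dimensional representation of trivial determinant. As in \cite{Cal}, the restriction of $\rho_5$ to $G_M$ is automorphic because it is a symmetric fourth power, and quadratic descent produces a candidate $\pi_5$ for $\pi(\rho_5)$. At a prime inert in $M$, descent determines only the square of the Satake parameter of $\pi_5$. Thus we face the following question:
\begin{quote}
Can a global property of $\pi_5$ detect a wrong sign in its Satake parameter at one individual prime?
\end{quote}
Let $\pi_4$ correspond to the standard representation. Up to a quadratic twist, the degree $40$ function $L(s,\pi_4\otimes\wedge^2\pi_5)$ has a pole at $s=1$. This function occurs in the constant term of an Eisenstein series on $E_8$, so the pole produces a square-integrable residue. Each local component of the residue is unitary, and we show that every wrong choice of signs gives a non-unitary representation. The reason to look at $E_8$ is that $S_5$ is the generic stabilizer of the prehomogeneous space $\bb{C}^4\otimes\wedge^2\bb{C}^5$ \cite{WY}. Unitarity of residues was used by Kim \cite{Kim99} and by Kim and Shahidi \cite{KS99} to exclude poles of $L$-functions. Here the pole is given and we extract local information from it.

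It remains to construct $\pi_4$. The standard representation is a twist of the tensor induction of an icosahedral representation of $G_M$ (\cite{Cal}, \cite{For}). In situation $(i)$ the latter is automorphic by the theorem of Pilloni and Stroh \cite{PS}. In situation $(ii)$ the field $M$ is imaginary quadratic, and the converse theorem asks for twists by Hecke characters of infinite order, which Artin holomorphy does not cover. We supply them in Proposition \ref{converse}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On unitary spherical representations}\label{local}

Let $k$ be a $p$-adic field with uniformizer $\varpi$ and residue cardinality $q$. Let $\mathbf{G}$ be a split adjoint group over $k$, with split maximal torus $\mathbf{T}$, Weyl group $\mathcal{W}$ and hyperspecial subgroup $\mathcal{K}$. We denote by $\Lambda$ the cocharacter lattice of $\mathbf{T}$ and by $\Phi\subset\Lambda$ the root system of the dual group. For $x\in\widehat{T}=\mathrm{Hom}(\Lambda,\bb{C}^\times)$ we write $\beta(x)$ for the value of $x$ at $\beta$, and we view $x$ as the unramified character $\beta(\varpi)\mapsto\beta(x)$ of $\mathbf{T}(k)$. A positive system $\Phi^+$ gives a normalized principal series $I(x)$, which we realize on a space of functions on $\mathcal{K}$ independent of $x$. Its irreducible spherical subquotient $V(x)$ determines, and is determined by, the $\mathcal{W}$-orbit of $x$.

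For a simple root $\beta$ there is an intertwining operator $I(x)\to I(s_\beta x)$, normalized to fix the spherical vector (Section 3, \cite{Cas}). It depends only on $\beta(x)$, is defined for $\beta(x)\ne q$, and is invertible for $\beta(x)\ne q^{\pm1}$. Composing these operators along a reduced expression of the longest element $w_0$ gives $N(x):I(x)\to I(w_0x)$, with one factor evaluated at $\beta(x)$ for each $\beta\in\Phi^+$.

\begin{lemma}\label{image}
If $\beta(x)\neq q$ for all $\beta\in\Phi^+$, then the image of $N(x)$ is $V(x)$.
\end{lemma}
\begin{proof}
The hypothesis implies that the spherical vector generates $I(x)$. This is Kato's criterion \cite{Kato}, and we recall the reason. Levi subgroups of $\mathbf{G}$ have connected center, so their unitary unramified principal series are irreducible \cite{Kato}. Hence, if $|\beta(x)|\le1$ for all $\beta\in\Phi^+$, then $I(x)$ is a standard module, and its unique irreducible quotient is spherical. Otherwise some simple root has $|\beta(x)|>1$. Then $I(x)\cong I(s_\beta x)$, the point $s_\beta x$ still satisfies the hypothesis, and it has fewer positive roots of absolute value greater than $1$. We conclude by induction.

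The same statement applies to the contragredient $I(w_0x^{-1})$ of $I(w_0x)$. Therefore every non-zero submodule of $I(w_0x)$ contains the spherical vector. The image of $N(x)$ is generated by that vector, so it is irreducible.
\end{proof}

Every $x\in\widehat{T}$ can be written uniquely as $x=tq^{-\nu}$, meaning $\beta(x)=\beta(t)q^{-\nu(\beta)}$, with $t$ unitary and $\nu\in\mathrm{Hom}(\Lambda,\bb{R})$. We set
\[
\Phi_t=\{\beta\in\Phi\ |\ \beta(t)=1\}.
\]
The next result is a form of the fundamental parallelepiped bound, which goes back to Barbasch; see \cite{JLLM} and the discussion in \cite{Ciu}. We include a proof because the dependence on $t$ is what matters to us.

\begin{proposition}\label{fpp}
Suppose $V(tq^{-\nu})$ is unitary, and let $\Delta$ be a base of $\Phi_t$ on which $\nu\ge0$. Then $\nu(\beta)\le1$ for all $\beta\in\Delta$.
\end{proposition}
\begin{proof}
The Hermitian dual of $V(tq^{-\nu})$ is $V(tq^{\nu})$, so some element of $\mathcal{W}$ fixes $t$ and sends $\nu$ to $-\nu$. The dual group is simply connected, hence the stabilizer of $t$ is the Weyl group of $\Phi_t$ by Steinberg's theorem. Let $w_t$ be its longest element with respect to $\Delta$. The forms $\nu$ and $-w_t\nu$ are $\Delta$-dominant and conjugate under that group, so they are equal.

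Suppose $\Delta'=\{\beta\in\Delta\ |\ \nu(\beta)>1\}$ is not empty. Let $\mu$ be the linear form equal to $1$ on $\Delta'$ and to $0$ on $\Delta\setminus\Delta'$ and on the orthogonal complement of $\Delta$. Since $-w_t$ preserves $\Delta'$, we have $w_t\mu=-\mu$. Consequently, for
\[
x_u=tq^{-\nu-u\mu},\qquad u\ge0,
\]
all the representations $V(x_u)$ are Hermitian.

We claim that $\dim V(x_u)^{\mathcal{K}'}$ is independent of $u$ for every open subgroup $\mathcal{K}'\subset\mathcal{K}$. Let $\Psi=\{\beta\in\Phi\ |\ \mu(\beta)=0\}$, and choose $\Phi^+$ such that $\mu\ge0$ on $\Phi^+$ and $\nu\geq0$ on $\Phi^+\cap\Psi$. Then $\Psi$ is a standard Levi subsystem, and a root $\beta\in\Phi^+$ is of one of three kinds.
\begin{itemize}
\item If $\beta\in\Psi$, then $\beta(x_u)$ is independent of $u$ and has absolute value at most $1$.
\item If $\beta\notin\Psi$ and $\beta\notin\Phi_t$, then $\beta(x_u)$ is not a positive real number.
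\item If $\beta\notin\Psi$ and $\beta\in\Phi_t$, then $\mu(\beta)>0$, so $\beta$ is a sum of elements of $\Delta$ at least one of which lies in $\Delta'$. Hence $0<\beta(x_u)<q^{-1}$.
\end{itemize}
In particular Lemma \ref{image} applies to $x_u$. We compute $N(x_u)$ with a reduced expression in which the factors attached to $\Phi^+\cap\Psi$ are applied first. These factors do not depend on $u$, and the remaining ones are invertible. So the kernel of $N(x_u)$ does not depend on $u$, which proves the claim.

Let $\omega_u$ be the spherical function of $V(x_u)$. The kernel $\omega_u(h^{-1}g)$ defines a Hermitian form on $C_c(\mathbf{G}(k)/\mathcal{K})$, continuous in $u$, and the quotient by its radical is $V(x_u)$. On the $\mathcal{K}'$-invariant functions the form has finite rank, independent of $u$ by the claim. Its positive and negative indices are lower semicontinuous and have constant sum, so they are constant. The form is positive semidefinite for $u=0$, hence for every $u$.

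It follows that $|\omega_u|\le1$. Therefore the eigenvalue on $V(x_u)^{\mathcal{K}}$ of any spherical Hecke operator is bounded in $u$. By the Satake isomorphism, the coefficients of $\prod_{\beta\in\Phi}(Z-\beta(x_u))$ are bounded. This is absurd, because $\beta(x_u)\to\infty$ for $\beta\in-\Delta'$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Eisenstein series on $E_8$}

\subsubsection*{Root computation.}
Let $x_1,\dots,x_4,y_1,\dots,y_5$ be the standard cocharacters of $\GL_4\times\GL_5$, and put $X=\sum x_i$, $Y=\sum y_j$. Consider the lattice
\[
\Lambda=\Big\{\sum m_ix_i+\sum n_jy_j\ \Big|\ m_i,n_j\in\bb{Z},\ \sum n_j=2\sum m_i\Big\}.
\]
We call $\ell=\sum m_i$ the \emph{level}. The quadratic form $\sum m_i^2+\sum n_j^2-\ell^2$ is even and positive definite on $\Lambda$. It takes the value $2$ on the following vectors, where $i\ne i'$ and $j\ne j'$:
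\[
\begin{array}{c|l|c}
\text{level}&\text{vectors}&\text{number}\\ \hline
0& x_i-x_{i'},\quad y_j-y_{j'}&32\\
1& x_i+y_j+y_{j'}&40\\
2& x_i+x_{i'}+Y-y_j&30\\
3& X-x_i+Y+y_j&20\\
4& X+2Y-y_j-y_{j'}&10\\
5& X+x_i+2Y&4.
\end{array}
\]
Together with their negatives they form a set $\Phi$ of $240$ vectors spanning $\Lambda$. So $\Phi$ is the root system $E_8$ and $\Lambda$ is its root lattice. From now on $\mathbf{G}$ is the split group of type $E_8$ over a number field $F$, with cocharacter lattice $\Lambda$ and coroots $\Phi$. The coroots of non-negative level define a maximal parabolic subgroup $\mathbf{P}$, and a comparison of root data identifies its Levi subgroup with
\[
\mathbf{H}=\{(g,h)\in\GL_4\times\GL_5\ |\ \det h=(\det g)^2\}.
\]
The fundamental weight attached to $\mathbf{P}$ is $\ell$, that is, the character $\det g$. A pair of diagonal matrices $A=(a_i)\in\GL_4(\bb{C})$, $B=(b_j)\in\GL_5(\bb{C})$ defines the point $t(A,B)\in\widehat{T}$ given by $x_i\mapsto a_i$, $y_j\mapsto b_j$.

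\subsubsection*{Residual representations.}
Let $\pi$ and $\pi'$ be cuspidal representations of $\GL_4(\bb{A}_F)$ and $\GL_5(\bb{A}_F)$, tempered at every place and with central characters of finite order. For $v$ outside a finite set $S$ of places, let $A_v$ and $B_v$ be diagonal representatives of their Satake parameters, and put $t_v=t(A_v,B_v)$. The Euler products
\[
L_d^S(s)=\prod_{v\notin S}\ \prod_{\beta\in\Phi,\ \ell(\beta)=d}\big(1-\beta(t_v)q_v^{-s}\big)^{-1},\qquad 1\le d\le5,
\]
converge absolutely for $\re(s)>1$, and $L_1^S(s)=L^S(s,\pi\otimes\wedge^2\pi')$.

\begin{theorem}\label{pole}
Suppose $L^S(s,\pi\otimes\wedge^2\pi')$ is unbounded as $s\to1^+$. Then, for all but finitely many $v$, the root system $\Phi_{t_v}$ has a base consisting of roots of level $0$ or $1$.
\end{theorem}
\begin{proof}
The group $\mathbf{H}$ contains $\mathrm{SL}_4\times\mathrm{SL}_5$. Hence the restrictions to $\mathbf{H}(\bb{A}_F)$ of the forms in $\pi\otimes\pi'$ make up a non-zero space of cusp forms, with central character of finite order. Let $\sigma$ be an irreducible summand. Each $\sigma_v$ is a constituent of the restriction of $\pi_v\otimes\pi_v'$, so it is tempered. After enlarging $S$, which does not affect the hypothesis, $\sigma_v$ is spherical with parameter $t_v$ for all $v\notin S$.

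Let $E(s,f)$ be the Eisenstein series attached to the representation $I(s)$ normalized-induced from $\sigma\otimes|\det g|^s$. The parabolic $\mathbf{P}$ is self-associate because $-1\in\mathcal{W}$, and the constant term along $\mathbf{P}$ is $f+\mathcal{M}(s)f$. If $f=\otimes f_v$ is spherical outside $S$, Langlands' formula \cite{Lan} reads
\[
\mathcal{M}(s)f=\prod_{d=1}^5\frac{L^S_d(ds)}{L_d^S(1+ds)}\cdot\bigotimes_{v\in S}\mathcal{M}_v(s)f_v\otimes\bigotimes_{v\notin S}f'_v,
\]
where the $f_v'$ are normalized spherical vectors. As $\sigma_v$ is tempered, the local intertwining operators $\mathcal{M}_v(s)$ are holomorphic and non-zero for $\re(s)>0$. Nine of the ten Euler products converge absolutely at $s=1$, and the tenth, $L_1^S(s)$, is unbounded. Thus $E(s,f)$ has a pole at $s=1$ for a suitable such $f$.

The poles in $\re(s)>0$ of a cuspidal Eisenstein series on a maximal parabolic are simple, and their residues are square-integrable (IV.3.11 and I.4.11, \cite{MW}). So the residue at $s=1$ is an equivariant map from $I(1)$ to $L^2(\mathbf{G}(F)\backslash\mathbf{G}(\bb{A}_F))$ which does not kill $f$. Take $v\notin S$ and fix the components of $f$ away from $v$. We obtain a $\mathbf{G}(F_v)$-equivariant map from $I(1)_v$ to a unitary representation, non-zero on the spherical vector. Its image is admissible and unitary, so the spherical subquotient $V(t_vq_v^{-\ell})$ of $I(1)_v$ is unitary. Since $\ell$ takes integer values, Proposition \ref{fpp} gives the result.
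\end{proof}

\begin{lemma}\label{exclude}
Let $A\in\GL_4(\bb{C})$ and $B\in\GL_5(\bb{C})$ be diagonal, with $\det A=-1$ and $\det B=1$. Suppose that $-1$ is an eigenvalue of $A$ and that, for $t=t(A,B)$, the system $\Phi_t$ has a base consisting of roots of level $0$ or $1$. Then:
\begin{itemize}
\item[$(a)$] $b_jb_{j'}=-1$ for some $j\ne j'$;
\item[$(b)$] if $A^2=1$, the eigenvalues of $B$ are not $1,-1,-1,-1,-1$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume $a_1=-1$. Then $\beta_5=X+x_1+2Y$ lies in $\Phi_t$ and has level $5$. It is a positive root for the given base, so it is a sum of simple roots, ordered so that every partial sum lies in $\Phi_t$. One of these partial sums has level $4$. The value of $X+2Y-y_j-y_{j'}$ at $t$ is $-(b_jb_{j'})^{-1}$, whence $(a)$.

Suppose now $A^2=1$ and $B=(1,-1,-1,-1,-1)$. Define a linear form $\lambda$ by
\[
\lambda(x_i)=\begin{cases}0& a_i=1\\ -1&a_i=-1,\end{cases}\qquad
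\lambda(y_j)=\begin{cases}1& j=1\\ 0&j>1.\end{cases}
\]
It vanishes on the roots of level $0$ in $\Phi_t$. A root $x_i+y_j+y_{j'}$ lies in $\Phi_t$ exactly when $a_i=1$ and $1\notin\{j,j'\}$, or $a_i=-1$ and $1\in\{j,j'\}$, and $\lambda$ vanishes on it in both cases. Hence $\lambda$ vanishes on $\Phi_t$. However, $\beta_3=X-x_1+Y+y_1$ lies in $\Phi_t$, and $\lambda(\beta_5-\beta_3)=\lambda(2x_1+Y-y_1)=-2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On quadratic descent}

Let $J/F$ be a Galois extension of number fields with group $S_5$, let $M=J^{A_5}$, and let $\theta$ generate $\Gal(M/F)$. The irreducible representations of $S_5$ are
\[
1,\quad\eta,\quad\rho_4,\quad\rho_4\otimes\eta,\quad\rho_5,\quad\rho_5\otimes\eta,\quad\rho_6,
\]
where $\eta$ is the sign, $\rho_4$ is the standard representation and $\det\rho_5=1$. We denote by $\rho_3,\rho_3'$ the irreducible $3$-dimensional representations of $A_5$. The character tables give
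\[
\wedge^2\rho_4=\rho_6=\mathrm{Ind}_{A_5}^{S_5}\rho_3,\qquad \wedge^2\rho_5=(\rho_4\otimes\eta)\oplus\rho_6,\qquad \Sym^2\rho_3=\Sym^2\rho_3'=1\oplus\rho_5|_{A_5}.
\]

We use quadratic base change and descent (Chapter 3, Theorem 4.2, \cite{AC}), the adjoint lift \cite{GJ}, and the exterior square for $\GL_4$ and symmetric fourth power for $\GL_2$ \cite{Kim03}. These transfers produce isobaric representations and agree with the local Langlands correspondence at every place; see also (Lemma VII.2.6, \cite{HT}) and \cite{Hen}. An isobaric representation matching an irreducible Artin representation is cuspidal, since its Rankin--Selberg product with its contragredient has a simple pole at $s=1$ \cite{JS}.

Throughout this section we assume that $\rho_4$ is automorphic, and we write $\pi_4=\pi(\rho_4)$.

\begin{proposition}\label{candidate}
The representations $\rho_6$ and $\rho_5|_{G_M}$ are automorphic. Moreover, there is a self-dual cuspidal representation $\pi_5$ of $\GL_5(\bb{A}_F)$, with trivial central character, whose base change to $M$ is $\pi(\rho_5|_{G_M})$.
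\end{proposition}
\begin{proof}
We have $\pi(\rho_6)=\wedge^2\pi_4$. This representation is isomorphic to its twist by $\eta$, so its base change to $M$ is $\Pi\boxplus\Pi^\theta$, with $\Pi$ cuspidal on $\GL_3(\bb{A}_M)$. Let $\omega$ be the central character of $\Pi$. As $\rho_6$ is self-dual, $\Pi^\vee$ is $\Pi$ or $\Pi^\theta$. In the identity
\[
L^S\big(s,\wedge^2(\rho_3\oplus\rho_3')\big)=L^S(s,\Pi^\vee\otimes\omega)\,L^S\big(s,(\Pi^\vee\otimes\omega)^\theta\big)\,L^S(s,\Pi\times\Pi^\theta),
\]
the left-hand side is finite at $s=1$ because $\wedge^2(\rho_3\oplus\rho_3')$ has no invariants. The first two factors on the right are cuspidal $L$-functions and do not vanish there. So the third has no pole, and $\Pi$ is self-dual.

In particular $\omega^2=1$. If a Frobenius element in $\Gal(J/M)$ has odd order, the value of $\omega$ on it has odd order, so it is $1$. These places have density $3/4$, hence $\omega=1$. A self-dual cuspidal representation of $\GL_3$ with trivial central character is the adjoint lift of a cuspidal representation $\tau$ of $\GL_2$ \cite{Ram14}. We put $\Sigma=\Sym^4\tau\otimes\omega_\tau^{-2}$.

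Let $w$ be any place of $M$ and let $\phi,\phi'$ be the parameters of $\Pi,\Pi^\theta$ at $w$. Their sum is the restriction of $\rho_3\oplus\rho_3'$, so they have finite image and no monodromy. For $g$ in the local Weil group, each of $\phi(g),\phi'(g),\rho_3(g),\rho_3'(g)$ has eigenvalues of the form $1,a,a^{-1}$. Therefore $\phi(g)$ is conjugate to $\rho_3(g)$ or to $\rho_3'(g)$. In either case $\mathrm{tr}\,\Sym^2\phi(g)=1+\mathrm{tr}\,\rho_5(g)$. Since $\Sym^2\phi$ is the parameter of $1\boxplus\Sigma$ at $w$, we find $\Sigma=\pi(\rho_5|_{G_M})$.

Thus $\Sigma$ is cuspidal and $\theta$-invariant. It has exactly two descents to $F$, which differ by $\eta$, and their central characters are $1$ and $\eta$ because $5$ is odd. Let $\pi_5$ be the first. Its contragredient is also a descent of $\Sigma$ with trivial central character, so $\pi_5$ is self-dual.
\end{proof}

For a place $v$ of $F$, let $\phi_v$ be the parameter of $\pi_{5,v}$ and let $D_v\subset S_5$ be a decomposition group. If $v$ splits in $M$, then $\phi_v\cong\rho_5|_{D_v}$. Otherwise, inducing from $M$ gives
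\[
\phi_v\oplus(\phi_v\otimes\eta)\cong\big(\rho_5\oplus(\rho_5\otimes\eta)\big)|_{D_v}.
\]
In all cases $\phi_v$ is a representation of $D_v$ which agrees with $\rho_5$ on $D_v\cap A_5$. In particular $\pi_5$ is tempered at every place.

\begin{proposition}\label{almost}
We have $\phi_v\cong\rho_5|_{D_v}$ for all but finitely many $v$.
\end{proposition}
\begin{proof}
For a large finite set $S$, the product
\[
L^S(s,\pi_4\otimes\wedge^2\pi_5)\cdot L^S\big(s,(\pi_4\otimes\eta)\otimes\wedge^2\pi_5\big)
\]
is the partial Artin $L$-function of $(\rho_4\otimes\wedge^2\rho_5)|_{G_M}$. This has a pole at $s=1$, because $\wedge^2\rho_5$ contains $\rho_4\otimes\eta$. Hence Theorem \ref{pole} applies to $\pi'=\pi_5$ and to some $\pi\in\{\pi_4,\pi_4\otimes\eta\}$. We will not need to know which.

Let $v$ be a prime unramified in $J$ and inert in $M$ at which the conclusion of Theorem \ref{pole} holds. Then $A_v=\pm\rho_4(\Fr_v)$. The matrix $B_v$ has determinant $1$, is conjugate to its inverse, and has square conjugate to $\rho_5(\Fr_v)^2$. Writing $\xi$ for a primitive cube root of unity, the eigenvalues allowed by these conditions are the following.
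\[
\begin{array}{c|c|c|c}
\Fr_v&\rho_4(\Fr_v)&\rho_5(\Fr_v)&\text{other possibilities for }B_v\\ \hline
(12)&1,1,1,-1&1,1,1,-1,-1&1,1,1,1,1\\
&&&1,-1,-1,-1,-1\\ \hline
(1234)&1,-1,i,-i&1,-1,-1,i,-i&1,1,1,i,-i\\ \hline
(12)(345)&1,-1,\xi,\xi^2&1,\xi,\xi^2,-\xi,-\xi^2&1,\xi,\xi^2,\xi,\xi^2\\
&&&1,-\xi,-\xi^2,-\xi,-\xi^2
\end{array}
\]
For either sign, $A_v$ has determinant $-1$ and has $-1$ as an eigenvalue, so Lemma \ref{exclude} applies. Part $(b)$ excludes the second entry of the last column. In each of the other four entries no two eigenvalues have product $-1$, so part $(a)$ excludes them. Thus $B_v$ is conjugate to $\rho_5(\Fr_v)$.
\end{proof}

We treat the remaining places by comparing functional equations, in the manner of Deligne and Serre (Th\'eor\`eme 4.6, \cite{DS}).

\begin{theorem}\label{descent}
Let $J/F$ be an $S_5$-extension of number fields. If $\rho_4$ is automorphic, then every irreducible representation of $\Gal(J/F)$ is automorphic.
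\end{theorem}
\begin{proof}
By Proposition \ref{candidate} and twisting by $\eta$, it suffices to show that the virtual representation $\delta_v=\phi_v-\rho_5|_{D_v}$ of $D_v$ is zero for every $v$. By Proposition \ref{almost} this holds outside a finite set $S$. Note that $\delta_v\otimes\eta=-\delta_v$, because the character of $\delta_v$ vanishes on even permutations.

Let $r\in\{1,\rho_4\}$ and let $\chi$ be a Hecke character of finite order. Dividing the functional equation of $L(s,\pi_5\times(\pi(r)\otimes\chi))$ by that of $L(s,\rho_5\otimes r\otimes\chi)$, we get
\[
\prod_{v\in S}\gamma(s,\delta_v\otimes r\otimes\chi_v,\psi_v)=1.
\]
For a local representation $V$ with finite image, at a finite or infinite place, the factor $\gamma(s,V,\psi_v)=\epsilon(s,V,\psi_v)L(1-s,V^\vee)/L(s,V)$ vanishes at $s=0$ to order equal to the multiplicity of the trivial representation in $V$. Writing $m_v(\chi_v)$ for that multiplicity in $\delta_v\otimes r\otimes\chi_v$, we find $\sum_{v\in S}m_v(\chi_v)=0$. The finite order characters $\chi_v$, for $v\in S$, can be prescribed independently (Chapter X, Theorem 5, \cite{AT}). So each function $m_v$ is constant, and it is zero because $m_v(\chi_v\eta_v)=-m_v(\chi_v)$.

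We have shown that $\delta_v$ is orthogonal to $\chi$ and to $\rho_4\otimes\chi$ for every linear character $\chi$ of $D_v$. It is also orthogonal to every representation isomorphic to its twist by $\eta$. These representations span the character ring of $D_v$. This is clear if $D_v$ is abelian or contained in $A_5$. Otherwise the solvable group $D_v$ is conjugate to $S_3$, $S_3\times S_2$, the dihedral group of order $8$, the Frobenius group of order $20$, or $S_4$. In each case $\rho_4|_{D_v}$ has exactly one non-linear constituent. Every non-linear irreducible representation of $D_v$ is a twist of it, except for the $2$-dimensional representation of $S_4$, which is isomorphic to its twist by $\eta$. Hence $\delta_v=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On icosahedral representations}

\subsubsection*{Tensor induction.}
We keep the fields $J/M/F$ and fix an embedding of $A_5$ in $\PGL_2(\bb{C})$. By Tate's theorem \cite{Ser}, the resulting projective representation of $G_M$ lifts to an Artin representation $\varrho_J:G_M\to\GL_2(\bb{C})$. The following lemma is essentially in (Section 3, \cite{Cal}). Fornea \cite{For} showed that in situation $(i)$ the lift can be chosen so that no twist is needed in its proof.

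\begin{lemma}\label{asai}
If $\varrho_J$ is automorphic, then so is $\rho_4$.
\end{lemma}
\begin{proof}
Let $\mathrm{As}(\varrho_J)$ be the tensor induction of $\varrho_J$ to $G_F$. It is automorphic, because the Asai transfer of a cuspidal representation of $\GL_2(\bb{A}_M)$, defined at every place by tensor induction of parameters, is automorphic on $\GL_4(\bb{A}_F)$ (Theorem D, \cite{Ram02}; \cite{Kri}). We show that $\mathrm{As}(\varrho_J)$ is a twist of $\rho_4$.

Since $\theta$ acts on $A_5$ by an outer automorphism, $\varrho_J$ and $\varrho_J^\theta$ lift the two inequivalent irreducible projective representations of $A_5$ of dimension $2$. Their tensor product is the projectivization of $\rho_4|_{A_5}$. So, in suitable bases, the projectivizations of $\mathrm{As}(\varrho_J)$ and $\rho_4$ agree on $G_M$. Their ratio at any element of $G_F$ then centralizes the image of $A_5$ in $\PGL_4(\bb{C})$. That centralizer is trivial, as $A_5$ is perfect and $\rho_4|_{A_5}$ is irreducible.
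\end{proof}

\subsubsection*{Imaginary quadratic fields.}
The idea of transporting holomorphy from some twists to others by means of the modular relation near a cusp is due to Booker \cite{Boo}. Its extension to number fields in \cite{BK} assumes holomorphy of all unramified twists, including those of infinite order. We need the following variant.

\begin{proposition}\label{converse}
Let $M$ be an imaginary quadratic field and $\varrho:G_M\to\GL_2(\bb{C})$ an irreducible Artin representation. If the completed $L$-function $\Lambda(s,\varrho\otimes\chi)$ is entire for every Hecke character $\chi$ of finite order, then $\varrho$ is automorphic.
\end{proposition}
\begin{proof}
For any Hecke character $\chi$, Brauer induction writes $\Lambda(s,\varrho\otimes\chi)$ as a quotient of entire functions of finite order. If it is entire, it therefore decreases rapidly in vertical strips, by the Phragm\'en--Lindel\"of principle. By the converse theorem (Theorems 11.3 and 12.2, \cite{JL}), it suffices to show that it is entire for all $\chi$. We view $M$ inside $\bb{C}$ and write $|\cdot|$ for the usual absolute value. After twisting by a power of the norm, $\chi_\infty(y)=(y/|y|)^{-k}$ with $k\in\bb{Z}$, and we may assume $k\ne0$. As $\varrho^\vee$ is a finite order twist of $\varrho$, the functional equation reduces us to proving that the finite part $L(s+\frac12,\varrho\otimes\chi)$ is holomorphic for $-\frac12<\re(s)<1$.

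\smallskip
\emph{Step 1: a modular relation.} Let $\tau=\otimes\tau_v$ be the admissible representation of $\GL_2(\bb{A}_M)$ attached to $\varrho$ place by place. We realize it in its Whittaker model for the standard character $\psi$, with $\psi_\infty(y)=e^{4\pi i\re(y)}$. Put
\[
a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad U(W)=\sum_{\alpha\in M^\times}W(a(\alpha)).
\]
The functional $U$ is invariant under the upper triangular subgroup of $\GL_2(M)$. If $W$ is $\mathrm{U}(2)$-finite and fixed by $a(y)$ for all $y$ in the unit circle of $\bb{C}^\times$, then
\begin{equation}\label{theta}
U(a(y)W)=U(wa(y)W)\qquad\text{for all }y\in\bb{A}_M^\times.
\end{equation}
Indeed, both sides are functions on the idele class group, invariant under the unit circle and under an open subgroup of the finite ideles. The characters of the quotient are finite order characters times powers of the norm. For these characters the two Mellin transforms continue to the same entire function, rapidly decreasing in vertical strips, by the hypothesis and the local and global functional equations. Mellin inversion gives \eqref{theta}, exactly as in the proof of (Theorem 11.3, \cite{JL}).

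The representation $\tau_\infty$ is induced from the trivial character. Its spherical vector satisfies $W_0(a(y))=\kappa_0(4\pi|y|)$, where $\kappa_0(r)=r\mathrm{K}_0(r)$. For $j\ge0$ let $W_j$ be the $j$-th derivative of $a(e^u)W_0$ at $u=0$, with $u$ real. It is $\mathrm{U}(2)$-finite and fixed by the unit circle, and
\[
wW_j=(-1)^jW_j,\qquad W_j(a(y))=\kappa_j(4\pi|y|),\qquad\kappa_j=\Big(r\frac{d}{dr}\Big)^j\kappa_0.
\]
Fix $j\not\equiv k\pmod 2$ and a vector $W_f$ in the finite part of $\tau$. The function $c(\alpha)=W_f(a(\alpha))$ on $M^\times$ is supported in a fractional ideal and has polynomial growth. Choose a non-zero ideal $\mathfrak{n}$ such that, for every non-zero $m\in\mathfrak{n}$, the vector $W_f$ is fixed by
\[
\gamma_m=\begin{pmatrix}1&0\\m&1\end{pmatrix}=n(1/m)\begin{pmatrix}1/m&0\\0&m\end{pmatrix}w\,n(1/m).
\]
Let $W=W_f\otimes n(-1/m)a(1/m)W_j$. The archimedean component of $n(1/m)W$ is $a(1/m)W_j$, so \eqref{theta} gives
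\[
U(\gamma_mW)=U(wn(1/m)W)=U(n(1/m)W)=U(W).
\]
On the other hand, $\gamma_mW=W_f\otimes n(1/m)a(1/m)wW_j$. Therefore the function on $\bb{C}^\times$ defined by
\[
R(z)=\sum_{\alpha\in M^\times}c(\alpha)h(\alpha/z),\qquad h(y)=\big(\psi_\infty(-y)-(-1)^j\psi_\infty(y)\big)\kappa_j(4\pi|y|),
\]
vanishes at every non-zero point of the lattice $\mathfrak{n}$.

\smallskip
\emph{Step 2: rapid decay.} Each function $(y\partial_y)^b(\bar y\partial_{\bar y})^{b'}h$ is $O(e^{-|y|})$ on $\bb{C}^\times$. Hence $R$ decreases rapidly as $z\to0$. Moreover, there is a constant $C$ such that, for every $N$, the partial derivatives of $R$ of order $N$ are $O_N(|z|^{C-N})$ as $z\to\infty$. Given a large $z$, choose an $N\times N$ grid of points of $\mathfrak{n}$ at distance $O_N(1)$ from $z$. The Taylor polynomial of degree less than $N$ of $R$ at a corner is $O_N(|z|^{C-N})$ on the grid, since $R$ vanishes there. By Lagrange interpolation its coefficients satisfy the same bound, and so does $R(z)$. Thus $R$ decreases rapidly at infinity too, and
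\[
\int_{\bb{C}^\times}R(z)(z/|z|)^k|z|^{-2s}\,d^\times z
\]
is entire. Put $n=|k|$. For $\re(s)\gg0$ we substitute $y=\alpha/z$ and use the formula $\int_0^{2\pi}e^{\pm ir\cos\vartheta-ik\vartheta}d\vartheta=2\pi(\pm i)^n\mathrm{J}_n(r)$. Since $j\not\equiv k\pmod2$, the integral is a non-zero constant times $(4\pi)^{-2s}D(s,W_f)I_j(s)$, where
\[
D(s,W_f)=\sum_{\alpha\in M^\times}c(\alpha)(\alpha/|\alpha|)^k|\alpha|^{-2s},\qquad I_j(s)=\int_0^\infty\kappa_j(r)\mathrm{J}_n(r)r^{2s}\frac{dr}{r}.
\]
The function $I_j$ is holomorphic for $\re(s)>-1$.

For a suitable $W_f$, the integral of $W_f(a(y))\chi(y)|y|_{\bb{A}}^s$ over the finite ideles equals $L(s+\frac12,\varrho\otimes\chi)$. The integrand is invariant under a compact open subgroup, whose product with $M^\times$ has finite index. If $y_1,\dots,y_e$ are coset representatives, the integral is a constant multiple of $\sum_i\chi(y_i)|y_i|_{\bb{A}}^sD(s,a(y_i)W_f)$. We conclude that $L(s+\frac12,\varrho\otimes\chi)I_j(s)$ is holomorphic for $\re(s)>-1$, for every $j\not\equiv k\pmod2$.

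\smallskip
\emph{Step 3: non-vanishing.} It remains to show that these $I_j$ have no common zero with $-\frac12<\re(s)<1$. The Mellin transforms of $\kappa_0$ and $\mathrm{J}_n$ are $2^{u-1}\Gamma(\frac{1+u}{2})^2$ and $2^{u-1}\Gamma(\frac{n+u}2)/\Gamma(\frac{n-u}2+1)$. So
\[
I_j(s)=\frac{2^{2s-2}}{2\pi i}\int_{\re(u)=0}(-u)^j\,\Theta(u)\,du,\qquad \Theta(u)=\Gamma\Big(\frac{1+u}2\Big)^2\frac{\Gamma\big(\frac{n+2s-u}{2}\big)}{\Gamma\big(\frac{n-2s+u}2+1\big)}.
\]
This holds for $-\frac12<\re(s)<\frac14$ by Fubini's theorem, and for $\re(s)>-\frac12$ by analytic continuation, since $\Theta$ decays exponentially on the imaginary axis. At a common zero, all moments of $\Theta(u)-(-1)^k\Theta(-u)$ on that axis would vanish. Exponential decay would then force $\Theta(u)=(-1)^k\Theta(-u)$ identically. But for $n\ge1$ and $-\frac12<\re(s)<1$, the function $\Theta$ has a double pole at $u=-1$ and at most a simple pole at $u=1$.
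\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Automorphy for quintic fields}

We rely on two results. The first is the theorem of Pilloni and Stroh (Th\'eor\`eme 0.3, \cite{PS}): an irreducible, totally odd, $2$-dimensional Artin representation over a totally real field is automorphic. For $\GL_2$, agreement at almost all places implies agreement at all places (Section 4, \cite{Gel}). The second is the holomorphy theorem (Theorem 1.1 of the preprint \cite{Liu}): the completed $L$-function of a non-trivial irreducible Artin representation over a number field is entire. It is needed only for part $(ii)$ below and for the consequences of that part.

\begin{theorem}\label{main}
Let $K/F$ be a quintic extension of number fields whose Galois closure $J/F$ has group $S_5$. Suppose that either
\begin{itemize}
\item[$(i)$] $F$ is totally real and $K$ has exactly one real place above each real place of $F$, or
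\item[$(ii)$] $F=\bb{Q}$ and $K$ has exactly three real places.
\end{itemize}
Then for every irreducible representation $\rho:\Gal(J/F)\to\GL_n(\bb{C})$ there is a cuspidal automorphic representation of $\GL_n(\bb{A}_F)$ whose Langlands parameter at every place is the restriction of $\rho$.
\end{theorem}
\begin{proof}
In case $(i)$ complex conjugations are double transpositions. Hence $M$ is totally real and $\varrho_J$ is totally odd, so $\varrho_J$ is automorphic by \cite{PS}, as observed in \cite{For}. In case $(ii)$ complex conjugation is a transposition, so $M$ is imaginary quadratic. The finite order twists of $\varrho_J$ are irreducible Artin representations of dimension $2$, and their completed $L$-functions are entire by \cite{Liu}. So $\varrho_J$ is automorphic by Proposition \ref{converse}. In both cases $\rho_4$ is automorphic by Lemma \ref{asai}, and Theorem \ref{descent} concludes the proof.
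\end{proof}

\begin{corollary}
Let $J/F$ be as in Theorem \ref{main}, and let $E_{/F}$ be an elliptic curve attached to a cuspidal representation $\pi_E$ of $\GL_2(\bb{A}_F)$. For all fields $F\subset F_1\subset F_2\subset J$, the functions $L(E/F_2,s)$ and $L(E/F_2,s)/L(E/F_1,s)$ are entire.
\end{corollary}
\begin{proof}
The representation $\mathrm{Ind}_{F_1}^F1$ is a summand of $\mathrm{Ind}_{F_2}^F1$. So both functions are products of Rankin--Selberg $L$-functions $L(s-\frac12,\pi_E\times\pi(\rho))$, with $\rho$ an irreducible representation of $S_5$. These are entire because no such $\rho$ has dimension $2$.
\end{proof}

\begin{corollary}
The strong Artin conjecture holds for the Galois closure over $\bb{Q}$ of every quintic number field that is not totally real. Ordered by absolute discriminant, these fields have density $25/26$ among all quintic fields. Those with one real place, for which \cite{Liu} is not needed, have density $15/26$.
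\end{corollary}
\begin{proof}
For Galois group $S_5$ this is Theorem \ref{main}. The other cases were already known. If the group is solvable, every irreducible representation is induced from a character of a normal subgroup with cyclic quotient, and \cite{AC} applies. If it is $A_5$, the associated icosahedral representations are odd, hence automorphic \cite{KW}, and all irreducible representations of $A_5$ are obtained from them by known transfers \cite{Kim04}. Finally, Bhargava \cite{Bha} showed that quintic fields with five, three and one real places occur in the proportions $1:10:15$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{JLLM25}

\bibitem[AC89]{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, 1989.

\bibitem[AT68]{AT} E. Artin and J. Tate, \emph{Class field theory}, Benjamin, 1968.

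\bibitem[Bha10]{Bha} M. Bhargava, \emph{The density of discriminants of quintic rings and fields}, Ann. of Math. 172 (2010).

\bibitem[Boo03]{Boo} A. Booker, \emph{Poles of Artin $L$-functions and the strong Artin conjecture}, Ann. of Math. 158 (2003).

\bibitem[BK11]{BK} A. Booker and M. Krishnamurthy, \emph{A strengthening of the $\GL(2)$ converse theorem}, Compos. Math. 147 (2011).

\bibitem[Cal13]{Cal} F. Calegari, \emph{The Artin conjecture for some $S_5$-extensions}, Math. Ann. 356 (2013); arXiv:1112.1152.

\bibitem[Cas80]{Cas} W. Casselman, \emph{The unramified principal series of $p$-adic groups I}, Compositio Math. 40 (1980).

\bibitem[Ciu25]{Ciu} D. Ciubotaru, \emph{Unitary representations attached to parabolic subgroups: the case of abelian unipotent radical}, arXiv:2510.11862.

\bibitem[DS74]{DS} P. Deligne and J.-P. Serre, \emph{Formes modulaires de poids $1$}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).

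\bibitem[For18]{For} M. Fornea, \emph{Growth of the analytic rank of modular elliptic curves over quintic extensions}, arXiv:1802.07290.

\bibitem[Gel97]{Gel} S. Gelbart, \emph{Three lectures on the modularity of $\bar\rho_{E,3}$ and the Langlands reciprocity conjecture}, in Modular forms and Fermat's last theorem, Springer, 1997.

\bibitem[GJ78]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem[HT01]{HT} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.

\bibitem[Hen09]{Hen} G. Henniart, \emph{Sur la fonctorialit\'e, pour $\GL(4)$, donn\'ee par le carr\'e ext\'erieur}, Mosc. Math. J. 9 (2009).

\bibitem[JL70]{JL} H. Jacquet and R. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, 1970.

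\bibitem[JS81]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

\bibitem[JLLM25]{JLLM} D. Jiang, B. Liu, C.-H. Lo and L. Mason-Brown, \emph{The FPP conjecture for $p$-adic groups}, arXiv:2509.18320.

\bibitem[Kat82]{Kato} S. Kato, \emph{Irreducibility of principal series representations for Hecke algebras of affine type}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1982).

\bibitem[KW09]{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture I, II}, Invent. Math. 178 (2009).

\bibitem[Kim99]{Kim99} H. Kim, \emph{Langlands--Shahidi method and poles of automorphic $L$-functions: application to exterior square $L$-functions}, Canad. J. Math. 51 (1999).

\bibitem[Kim03]{Kim03} H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. 16 (2003).

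\bibitem[Kim04]{Kim04} H. Kim, \emph{An example of non-normal quintic automorphic induction and modularity of symmetric powers of cusp forms of icosahedral type}, Invent. Math. 156 (2004).

\bibitem[KS99]{KS99} H. Kim and F. Shahidi, \emph{Symmetric cube $L$-functions for $\GL_2$ are entire}, Ann. of Math. 150 (1999).

\bibitem[Kri03]{Kri} M. Krishnamurthy, \emph{The Asai transfer to $\GL_4$ via the Langlands--Shahidi method}, Int. Math. Res. Not. (2003).

\bibitem[Lan71]{Lan} R. Langlands, \emph{Euler products}, Yale University Press, 1971.

\bibitem[Liu26]{Liu} B. Liu, \emph{Two alternative proofs of Artin holomorphy and the extended Riemann hypothesis, with applications}, arXiv:2612.28560.

\bibitem[MW95]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, 1995.

\bibitem[PS16]{PS} V. Pilloni and B. Stroh, \emph{Surconvergence, ramification et modularit\'e}, Ast\'erisque 382 (2016).

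\bibitem[Ram02]{Ram02} D. Ramakrishnan, \emph{Modularity of solvable Artin representations of $\mathrm{GO}(4)$-type}, Int. Math. Res. Not. (2002).

\bibitem[Ram14]{Ram14} D. Ramakrishnan, \emph{An exercise concerning the selfdual cusp forms on $\GL(3)$}, Indian J. Pure Appl. Math. 45 (2014).

\bibitem[Ser77]{Ser} J.-P. Serre, \emph{Modular forms of weight one and Galois representations}, in Algebraic number fields, Academic Press, 1977.

\bibitem[Wan26]{Wang} J. Wang, \emph{Strong Artin conjecture for generalized octahedral representations in $\GL_3$}, arXiv:2609.38231.

\bibitem[WY92]{WY} D. Wright and A. Yukie, \emph{Prehomogeneous vector spaces and field extensions}, Invent. Math. 110 (1992).

\end{thebibliography}

\end{document}
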